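\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,longtable,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\divisor}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Cubic twists of the Fermat curve of rank at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The elliptic curves $x^3+y^3=k$ decide which integers are sums of two
rational cubes, and they have been studied since the nineteenth
century. Individual curves of rank as large as $11$ are known, but much
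less is known about the ranks that occur infinitely often. Stewart and
Top showed in 1995 that infinitely many of these curves have rank at
least $3$ over $\Q$. We prove that infinitely many have rank at least
$6$. The main tool is a base change, from $\P^1$ to a curve of genus
one, that triples the rank of a family of cubic twists. It applies when
the twisting polynomial is a product of two cubic forms whose resultant
is a cube. We exhibit a family of rank at least $2$ with this property,
for which the genus one curve has infinitely many rational points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sums of two cubes}
For a nonzero rational number $k$, let $E_k$ be the elliptic curve
\[
  x^3+y^3=k.
\]
Up to isomorphism it depends only on $k$ modulo cubes, so one may take
$k$ to be a cube-free positive integer. The curves $E_k$ are the cubic
twists of the Fermat curve. It is not known whether their ranks over
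$\Q$ are bounded. A basic quantitative form of this problem asks for
which $r$ there are infinitely many cube-free $k$ with
$\rank E_k(\Q)\ge r$. Stewart and Top (\cite{StewartTop}) obtained
$r=3$, and this is the best published value that we know of. We double
it.

\medskip

\noindent\textbf{Theorem \ref{thm:Main}.}
There are infinitely many cube-free positive integers $k$ such that
$x^3+y^3=k$ has rank at least $6$ over $\Q$.

\medskip

The problem has a geometric form. An $r$-tuple of points on a common
twist $E_k$ gives a rational point of the toroidal orbifold
$[E_1^r/\mu_3]$. One therefore looks for curves of genus $0$ or $1$ in
this orbifold, with infinitely many rational points, along which the
$r$ points stay independent. Such curves become scarce as $r$ grows:
the quotient $E_1^r/\mu_3$ is rational for $r=2$, is Calabi--Yau for
$r=3$, and has terminal singularities for $r\ge4$.

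Our curve comes from a general construction. Let $A$ and $B$ be binary
cubic forms. The map $A/B:\P^1\to\P^1$ has degree three, and its Galois
closure generally has genus one. If the resultant of $A$ and $B$ is a
cube, then on an unramified cover $C$ of the Galois closure, the values
of $AB$ at the three points of a fibre agree modulo cubes. Each point
of the twist by $AB$ then gives three points of a single twist over
$C$.

\medskip

\noindent\textbf{Theorem \ref{thm:Tripling}.}
Let $(A,B)$ be an admissible pair over a field $K$ of characteristic
zero (Definition \ref{def:Admissible}). There are a genus one curve
$C/K$ and a function $\kappa\in K(C)$, both explicit, such that
\[
  \rank E_\kappa(K(C))\ \ge\ 3\cdot\rank E_{AB}(K(t)).
\]

\medskip

To deduce Theorem \ref{thm:Main} we need an admissible pair of rank at
least two over $\Q$ for which $C(\Q)$ is infinite. Put
\[
  p=t^2+22t+125,\qquad q=t^2-22t-343.
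\]
These polynomials satisfy
\[
  tp-q=(t+7)^3,\qquad t(t+9)^3-(3t+35)^3=pq.
\]
The two identities play two roles:
\begin{enumerate}
\item Each gives a point on the twist by $tpq$, and these points are
  independent (Proposition \ref{prop:RankTwo}).
\item Together they force the resultant of $A=tq$ and $B=p$ to be a
  cube (Proposition \ref{prop:Resultant}).
\end{enumerate}
The curve $C$ of this pair is isogenous to
$y^2=x^3+2013x^2+395136x$, which has positive rank. Every computation
in the proof can be checked by hand.

Stewart and Top found families of ranks $2$ and $3$ over $\Q(t)$, and
counted their specializations. Another family of rank $2$ is given in
\cite{ChanEtAl}. Elkies and Rogers (\cite{ElkiesRogers}) found
individual curves $E_k$ of rank up to $11$ by searching on cubic
surfaces that parametrize pairs of points on a common twist. For the
typical behaviour of $E_k$, see \cite{KoymansSmith}. If one allows all
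sextic twists, which form a much larger family, then Mestre
(\cite{Mestre1992,Mestre1995}) obtained infinitely many curves of rank
at least $7$. Over $\C(t)$ there is a sextic twist of rank $76$
(\cite{Rank76}). Theorem \ref{thm:Tripling} appears to be related to
that construction, but the difficulty here is to make the points
rational over $\Q$.

Several ingredients are borrowed. Using the roots of a pencil of cubics
to obtain several points on one twist goes back to Mestre's work on
quadratic twists (\cite{Mestre1992}). Testing independence with
differentials is the method of \cite{StewartTop}. Raising the rank by
passing to a base of genus one is also standard; see for instance
\cite{RubinSilverberg,Elkies2026}. In those papers each quadratic
extension of the base adds one point. The new feature here is that a
single base change multiplies the whole Mordell--Weil group.

We say nothing about whether the ranks of the $E_k$ are bounded. Also,
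since the proof ends with a specialization theorem, it does not name a
particular $k$.

\medskip

\noindent\textbf{Plan of the paper.} Section \ref{sec:Background}
collects standard facts about cubic twists and specialization. Section
\ref{sec:Sextic} introduces the family of rank two. In Section
\ref{sec:Curves} we attach the curve $C$ to an admissible pair, and in
Section \ref{sec:Tripling} we prove that it triples the rank. Section
\ref{sec:Calculating} computes $C$ for our family, and Section
\ref{sec:Specializing} completes the proof of Theorem \ref{thm:Main}.
The notation is listed in Section \ref{sec:Notation}.

\section{Background}\label{sec:Background}
Throughout, $K$ is a field of characteristic zero and
$\omega\in\Kbar$ is a primitive cube root of unity. Curves are smooth
and projective.

\subsection{The curves $E_k$ and $H_k$}\label{sec:Hk}
It is convenient to replace $E_k$ by an isogenous curve.

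\begin{Def}
For $k\in K^*$, let $H_k$ be the plane cubic with affine equation
\[
  uv(u+v)=k.
\]
We take as origin the point at infinity on the line $u=0$.
\end{Def}

The formula $(x,y)\mapsto(x^2/y,\,y^2/x)$ defines a nonconstant
morphism $E_k\to H_k$ over $K$. Hence $E_k$ and $H_k$ are isogenous
over $K$, and
\begin{equation}\label{eqn:SameRank}
  \rank E_k(K)=\rank H_k(K).
\end{equation}
The functions $x=4v(u+v)$ and $y=4v(u+v)(u+2v)$ identify $H_k$ with
\begin{equation}\label{eqn:Weierstrass}
  y^2=x^3+16k^2.
\end{equation}

For $c\in K^*$, the map $(u,v)\mapsto(cu,cv)$ is an isomorphism of
elliptic curves $H_k\to H_{c^3k}$. For $\zeta\in\mu_3$ it gives an
automorphism $[\zeta]$ of $H_k$ over $\Kbar$. Since $[\omega]$ has
order three,
\begin{equation}\label{eqn:Omega}
  1+[\omega]+[\omega^2]=0
\end{equation}
in the endomorphism ring.

\subsection{A test for independence}
The following is the differential test of \cite{StewartTop}, written
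for the model $H_k$. Primes denote derivatives with respect to $t$.

\begin{lem}\label{lem:Wronskian}
Let $k\in K(t)^*$. The map $W:H_k(K(t))\to K(t)$ given by
\[
  W(u,v)=uv'-vu',
\]
and by $W=0$ at the three points at infinity, is a group homomorphism.
\end{lem}

\begin{proof}
Put $f=uv(u+v)$. On the curve $H_1$, Euler's identity gives
\[
  \eta:=u\,dv-v\,du=\frac{3\,dv}{\partial f/\partial u},
\]
so $\eta$ is an invariant differential. Let $Y$ be the curve with
function field $K(t,s)$, where $s^3=k$. Sending $(u,v)$ to $(u/s,v/s)$
defines a homomorphism from $H_k(K(t))$ to the group of morphisms
$Y\to H_1$. The pullback of $\eta$ under the morphism attached to a
point $P$ is $W(P)\,dt/s^2$. Pullback of an invariant differential is
additive in the morphism.
\end{proof}

\subsection{Specialization}
We use two finiteness theorems.

\begin{thm}[Silverman, {\cite[Theorem C]{Silverman}}]\label{thm:Silverman}
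Let $C$ be a curve over a number field $K$, and let $\mathcal{E}$ be an
elliptic curve over $K(C)$ that is not isogenous over $\Kbar(C)$ to a
constant curve. Then the specialization map
$\mathcal{E}(K(C))\to\mathcal{E}_z(K)$ is defined and injective for all
but finitely many $z\in C(K)$.
\end{thm}

\begin{thm}[Faltings, \cite{Faltings}]\label{thm:Faltings}
A curve of genus at least two over a number field has finitely many
rational points.
\end{thm}

\section{The family of rank two}\label{sec:Sextic}

\subsection{Notation}
We fix the following polynomials in $\Q[t]$:
\begin{align*}
  p&=t^2+22t+125, & q&=t^2-22t-343, & k(t)&=tpq,\\
  \ell&=t+7, & a&=t+9, & b&=3t+35.
\end{align*}
We think of $k(t)$ as a binary sextic with one root at $t=\infty$.

\begin{lem}\label{lem:Identities}
We have $tp-q=\ell^3$ and $ta^3-b^3=pq$.
\end{lem}

\begin{proof}
Both sides of the first identity equal $t^3+21t^2+147t+343$. Both sides
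of the second equal $t^4-702t^2-10296t-42875$.
\end{proof}

\subsection{Two independent points}

\begin{prop}\label{prop:RankTwo}
The points
\[
  P=\left(\frac{q}{\ell},\ \ell^2\right),\qquad
  Q=\left(\frac{pq}{ab},\ \frac{b^2}{a}\right)
\]
lie in $H_{k(t)}(\Q(t))$ and are linearly independent over $\Z$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Identities}, the sum of the two coordinates is
$tp/\ell$ for $P$ and $ta^2/b$ for $Q$. In both cases it follows that
$uv(u+v)=tpq$.

For $P$ we compute
\[
  W(P)=3q-\ell q'=t^2-58t-875.
\]
For $Q$ we use $uv'-vu'=(u+v)v'-v(u+v)'$, which gives
\[
  W(Q)=t(6a-b)-\bigl((a+2t)b-3ta\bigr)=-3t^2-86t-315.
\]
These two polynomials are not proportional. By Lemma
\ref{lem:Wronskian}, $P$ and $Q$ are independent.
\end{proof}

\subsection{The resultant}

\begin{prop}\label{prop:Resultant}
Let $A=tq$, and let $\beta,\beta'$ be the roots of $p$. Then
$A(\beta)A(\beta')=100^3$.
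\end{prop}

\begin{proof}
We have $\beta\beta'=125$. The first identity of Lemma
\ref{lem:Identities} gives $q(\beta)=-(\beta+7)^3$, and likewise for
$\beta'$. Hence
\[
  q(\beta)q(\beta')=p(-7)^3=20^3.
\]
The product of $125$ and $20^3$ is $100^3$.
\end{proof}

\begin{rem}
It is no accident that $\beta\beta'$ is a cube. The second identity of
Lemma \ref{lem:Identities} gives $\beta=(b(\beta)/a(\beta))^3$, and one
takes the norm. Thus the same identities that produce $P$ and $Q$ make
the resultant a cube.

The choice of factorization $k(t)=(tq)\cdot p$ matters. The pencil
spanned by $tp$ and $q$ contains the cube $\ell^3$, so Theorem
\ref{thm:Tripling} does not apply to it.
\end{rem}

\begin{rem}
This remark records how $p$ and $q$ were found, and is not used later.
Six points on $\P^1$ are parametrized by a three-dimensional ball
quotient (\cite{DeligneMostow}). Each point on the associated twist
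imposes one condition, so two points leave a Shimura curve. Searching
along such curves is the strategy that Elkies uses for K3 surfaces of
high rank (\cite{Elkies2026}). We imposed two identities of the shapes
in Lemma \ref{lem:Identities} with unknown coefficients. One component
of the solution set is the genus one curve
\[
  y^2=3(8x^4-4x^3+3x^2-4x+8),
\]
and our pair comes from a point with $x=1/2$.
\end{rem}

\section{The curves attached to a pencil of cubics}\label{sec:Curves}

\subsection{Admissible pairs}
Let $A,B\in K[t]$ be monic, of degrees $3$ and $2$. We regard $B$ as a
cubic form with a root at infinity. Let $\beta,\beta'\in\Kbar$ be the
roots of $B$, let $\nu$ be an indeterminate, and put
\[
  \Delta(\nu)=\disc_t(A-\nu B).
\]
This polynomial has degree at most $4$, and the coefficient of $\nu^4$
is $\disc B$.

\begin{Def}\label{def:Admissible}
The pair $(A,B)$ is \emph{admissible} if
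\begin{enumerate}
\item $\Delta$ has four distinct roots, all nonzero, and
\item $A(\beta)A(\beta')=\rho^3$ for some $\rho\in K^*$.
\end{enumerate}
\end{Def}

For the rest of this section and the next, we fix an admissible pair
and a choice of $\rho$. Note that $A$ and $B$ are coprime by (2), and
that $\beta\ne\beta'$ by (1).

\subsection{The curve $F$}

\begin{Def}
Let $t_0,t_1,t_2$ be the roots of $A-\nu B$ in an algebraic closure of
$K(\nu)$. Let $F$ be the curve with function field
$K(\nu,t_0,t_1,t_2)$.
\end{Def}

\begin{lem}\label{lem:F}
The curve $F$ is geometrically irreducible of genus one. The map
$\nu:F\to\P^1$ is geometrically Galois with group $S_3$, and it is
unramified over $0$ and $\infty$.
\end{lem}

\begin{proof}
Since $A$ and $B$ are coprime, $A-\nu B$ is irreducible over
$\Kbar(\nu)$. Its discriminant is not a square, so its Galois group
over $\Kbar(\nu)$ is $S_3$. It follows that $K$ is algebraically closed
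in $K(F)$.

The function $A/B$ has three simple poles, so there is no ramification
over $\infty$. Over a finite value of $\nu$, ramification can occur
only at a root of $\Delta$. At each of these four roots $\Delta$
vanishes simply, so the inertia group is generated by a transposition.
The Riemann--Hurwitz formula gives $2g(F)-2=-12+4\cdot3=0$.
\end{proof}

Each $t_j$ has degree two on $F$. Let $D_j$ be its divisor of poles.

\begin{lem}\label{lem:Divisors}
On $F$ we have:
\begin{enumerate}
\item $B(t_0)B(t_1)B(t_2)=\rho^3$,
\item $\divisor\bigl(B(t_1)/B(t_0)\bigr)=3(D_0-D_1)$, and
\item $D_0$ and $D_1$ are not linearly equivalent over $\Kbar$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Substituting $t=\beta$ in $A-\nu B=\prod_j(t-t_j)$ gives
$\prod_j(t_j-\beta)=-A(\beta)$. Multiply this by the same equation for
$\beta'$.

(2) The $t_j$ are integral over $K[\nu]$. Together with (1), this shows
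that each $B(t_j)$ is a unit away from the poles of $\nu$. There are
six such poles, all simple. At each of them, one of the $t_j$ has a
simple pole, and the other two take the values $\beta$ and $\beta'$.
Thus the divisor of poles of $\nu$ is $D_0+D_1+D_2$.

Consider one of these six points. If $t_j$ has a pole there, then
$B(t_j)$ has a double pole. If not, then $B(t_j)=A(t_j)/\nu$ has a
simple zero, because $A(\beta)A(\beta')\ne0$. Therefore
\[
  \divisor B(t_j)=D_0+D_1+D_2-3D_j,
\]
and (2) follows.

(3) Suppose that $\divisor h=D_0-D_1$ with $h\in\Kbar(F)$. The divisors
$D_0$ and $D_1$ are disjoint, so $h$ is not constant. By Riemann--Roch,
the functions with poles bounded by $D_j$ are spanned by $1$ and $t_j$.
Hence $h$ is a linear polynomial in $t_1$, and $1/h$ is a linear
polynomial in $t_0$. Then $\Kbar(t_0)=\Kbar(t_1)$, which contradicts
the fact that the Galois group is $S_3$.
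\end{proof}

\subsection{The curve $C$}

\begin{Def}\label{def:C}
Let $C$ be the curve with function field $K(F)(r)$, where
\[
  r^3=\frac{B(t_1)}{B(t_0)}.
\]
In $K(C)$ we set
\[
  r_0=1,\qquad r_1=r,\qquad r_2=\frac{\rho}{r\,B(t_0)},\qquad
  \kappa=A(t_0)B(t_0).
\]
\end{Def}

\begin{prop}\label{prop:C}
\begin{enumerate}
\item The curve $C$ is geometrically irreducible of genus one, and
  $C\to F$ is unramified of degree three.
\item For $j=0,1,2$ we have $A(t_j)B(t_j)=r_j^6\,\kappa$.
\item There is an automorphism $\gamma$ of $\Kbar(C)$ over $\Kbar(F)$
  with $\gamma(r_j)=\omega^jr_j$ for $j=0,1,2$.
\item The function $\kappa$ has a simple zero on $C$.
\end{enumerate}
\end{prop}

\begin{proof}
By parts (2) and (3) of Lemma \ref{lem:Divisors}, the function
$B(t_1)/B(t_0)$ is not a cube in $\Kbar(F)$, but its divisor is
divisible by three. This proves (1).

By part (1) of that lemma, $B(t_j)=r_j^3B(t_0)$ for all three $j$.
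Since $A(t_j)=\nu B(t_j)$, we get
\[
  A(t_j)B(t_j)=\nu B(t_j)^2=r_j^6\,\nu B(t_0)^2=r_j^6\,\kappa,
\]
which is (2).

For (3), take the automorphism with $\gamma(r)=\omega r$. It multiplies
$r_2$ by $\omega^{-1}=\omega^2$.

For (4), recall that $\kappa=\nu B(t_0)^2$. The zeros of $\nu$ on $C$
are simple, by Lemma \ref{lem:F} and (1), and $B(t_0)$ is a unit at
each of them.
\end{proof}

\section{The tripling theorem}\label{sec:Tripling}
Substituting $t_j$ for $t$ embeds $H_{AB}(K(t))$ in
$H_{A(t_j)B(t_j)}(K(C))$. By Proposition \ref{prop:C}(2), scaling by
$r_j^{-2}$ identifies the latter curve with $H_\kappa$. We obtain three
injective homomorphisms
\begin{align*}
  \iota_j:H_{AB}(K(t))&\longrightarrow H_\kappa(K(C)),\\
  (u(t),v(t))&\longmapsto
  \left(\frac{u(t_j)}{r_j^2},\ \frac{v(t_j)}{r_j^2}\right),
  \qquad j=0,1,2.
\end{align*}

\begin{thm}[Tripling]\label{thm:Tripling}
Let $(A,B)$ be an admissible pair over $K$. The kernel of
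\[
  \iota_0+\iota_1+\iota_2:\ H_{AB}(K(t))^3\longrightarrow H_\kappa(K(C))
\]
is killed by $3$. In particular,
$\rank E_\kappa(K(C))\ge3\cdot\rank E_{AB}(K(t))$.
\end{thm}

\begin{proof}
The automorphism $\gamma$ fixes $\kappa$, so it acts on the group
$H_\kappa(\Kbar(C))$. It also fixes $\omega$, so this action commutes
with $[\omega]$. Since $\gamma$ fixes $t_j$ and multiplies $r_j^{-2}$
by $\omega^{-2j}=\omega^j$, we have
\[
  \gamma\circ\iota_j=[\omega^j]\circ\iota_j.
\]
For $m=0,1,2$, define an endomorphism of $H_\kappa(\Kbar(C))$ by
\[
  \pi_m=\sum_{i=0}^2[\omega^{-im}]\,\gamma^i.
\]
Then
\[
  \pi_m\circ\iota_j=\sum_{i=0}^2[\omega^{i(j-m)}]\circ\iota_j.
\]
This equals $3\iota_j$ if $j=m$. It vanishes if $j\ne m$, by
\eqref{eqn:Omega}.

Now suppose that $\iota_0(P_0)+\iota_1(P_1)+\iota_2(P_2)=0$. Applying
$\pi_m$ gives $\iota_m(3P_m)=0$, and hence $3P_m=0$, for each $m$. The
statement about ranks follows from \eqref{eqn:SameRank}.
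\end{proof}

\section{Calculating the curve $C$}\label{sec:Calculating}
From now on $K=\Q$ and
\[
  A=tq=t^3-22t^2-343t,\qquad B=p=t^2+22t+125,
\]
so that $AB=k(t)$.

\begin{prop}\label{prop:Admissible}
The pair $(A,B)$ is admissible, with $\rho=100$. Writing
$n=(\nu+55)/3$, we have
\begin{equation}\label{eqn:Delta}
  \Delta=-36^2\,(n^4-2013n^2+395136).
\end{equation}
\end{prop}

\begin{proof}
In the variable $w=t+11$ we have $B=w^2+4$ and
$A=w^3-55w^2+504w-220$. Therefore
\[
  A-\nu B=w^3-3nw^2+504w-12n.
\]
The discriminant of this cubic is
\[
  -1296\,n^4+(2286144+326592-3888)\,n^2-512096256,
\]
which is \eqref{eqn:Delta}. Since
\[
  2013^2-4\cdot395136=65\cdot195^2\ne0
\]
and $395136\ne0$, the four roots of $\Delta$ are distinct. Also
$\Delta(0)=\disc(tq)\ne0$, because $q(0)\ne0$ and $\disc q=1856$.
Condition (2) of Definition \ref{def:Admissible} is Proposition
\ref{prop:Resultant}.
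\end{proof}

\begin{lem}\label{lem:Point}
The curve $C$ has a rational point.
\end{lem}

\begin{proof}
We have
\begin{align*}
  A(-8)&=824, & B(-8)&=13,\\
  A(103)&=824000, & B(103)&=13000.
\end{align*}
So for $\nu=824/13$, the cubic $A-\nu B$ has the roots $-8$ and $103$.
Its three roots sum to $22+\nu$, so the third is $-125/13$. Moreover
$B(103)/B(-8)=10^3$.

Over the locus $\Delta\ne0$ of the affine $\nu$-line, the equations
\[
  A-\nu B=\prod_j(t-t_j),\qquad r^3B(t_0)=B(t_1)
\]
define a finite \'etale cover of degree $18$. This cover is an open
subset of $C$. The three roots found above are distinct, so
\[
  (\nu,t_0,t_1,t_2,r)=
  \left(\frac{824}{13},\ -8,\ 103,\ -\frac{125}{13},\ 10\right)
\]
is a rational point of it.
\end{proof}

\begin{prop}\label{prop:Infinite}
The set $C(\Q)$ is infinite.
\end{prop}

\begin{proof}
Let $J$ be the elliptic curve
\[
  y^2=x(x^2+2013x+395136).
\]
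Put $\delta=(t_0-t_1)(t_0-t_2)(t_1-t_2)\in\Q(C)$, so that
$\delta^2=\Delta$. By \eqref{eqn:Delta}, the formulas
\[
  x=-n^2,\qquad y=\frac{n\delta}{36}
\]
define a nonconstant morphism $C\to J$ over $\Q$. By Proposition
\ref{prop:C}(1) and Lemma \ref{lem:Point}, $C$ is an elliptic curve
over $\Q$. It is therefore isogenous to $J$ over $\Q$, and it suffices
to find a point of infinite order in $J(\Q)$.

At $x=-324=-18^2$ we have
\[
  x^2+2013x+395136=-152100=-390^2.
\]
Thus $R=(-324,\,7020)$ lies on $J$. The duplication formula gives
\[
  x(2R)=\left(\frac{324^2-395136}{2\cdot7020}\right)^2
       =\left(\frac{62}{3}\right)^2,
\]
which is not an integer. By the Nagell--Lutz theorem, $2R$ has infinite
order.
\end{proof}

\section{Specializing to rational twists}\label{sec:Specializing}

\begin{thm}\label{thm:Main}
There are infinitely many cube-free positive integers $k$ such that
$x^3+y^3=k$ has rank at least $6$ over $\Q$.
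\end{thm}

\begin{proof}
By Propositions \ref{prop:RankTwo} and \ref{prop:Admissible} and
Theorem \ref{thm:Tripling}, the six points
\[
  \iota_j(P),\quad\iota_j(Q),\qquad j=0,1,2,
\]
are independent in $H_\kappa(\Q(C))$.

By Proposition \ref{prop:C}(4), $\kappa$ has a simple zero. There the
discriminant of the model \eqref{eqn:Weierstrass} vanishes to order
$4$, so $H_\kappa$ has bad reduction. In particular $H_\kappa$ is not
isogenous to a constant curve, even over $\overline{\Q}(C)$. By Theorem
\ref{thm:Silverman} and \eqref{eqn:SameRank},
\[
  \rank E_{\kappa(z)}(\Q)\ge6
\]
for all but finitely many $z\in C(\Q)$. By Proposition
\ref{prop:Infinite}, there are infinitely many such $z$.

It remains to show that the values $\kappa(z)$ fall into infinitely
many classes in $\Q^*/(\Q^*)^3$. Fix $c\in\Q^*$. Any $z\in C(\Q)$ with
$\kappa(z)\in c\,(\Q^*)^3$ lifts to a rational point of the cover
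\[
  C_c:\quad c\,s^3=\kappa.
\]
This cover of $C$ is totally ramified over a simple zero of $\kappa$.
Hence $C_c$ is geometrically irreducible of genus at least two. By
Theorem \ref{thm:Faltings}, each class arises from only finitely many
$z$.

Finally, each class in $\Q^*/(\Q^*)^3$ contains exactly one cube-free
positive integer, and $E_k$ depends only on the class of $k$.
\end{proof}

\begin{rem}
Some points of $C(\Q)$ must indeed be excluded. At the point of Lemma
\ref{lem:Point} we have $\kappa=10712$. There $\iota_1(P)$ and
$\iota_0(Q)$ specialize to $(8/11,\,121)$ and $(-1339/11,\,121)$. These
differ by a permutation of $u$, $v$ and $-u-v$, so they agree up to
sign and $3$-torsion.
\end{rem}

\begin{rem}
The curve promised in the introduction is obtained as follows. The six
points above define a $\mu_3$-equivariant morphism from the curve
$C_1:s^3=\kappa$ to $H_1^6$. Passing to quotients gives a map
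$C\to H_1^6/\mu_3$ over $\Q$.

The invariant differentials of the six factors pull back to
\[
  \frac{W(P)(t_j)\,dt_j}{(r_j^2s)^2},\qquad
  \frac{W(Q)(t_j)\,dt_j}{(r_j^2s)^2},\qquad j=0,1,2.
\]
Extend $\gamma$ to $C_1$ by fixing $s$. The forms with different $j$
lie in different eigenspaces of $\gamma$, and the two forms with the
same $j$ are not proportional. So the six forms are linearly
independent over $\C$, and the image of $C_1$ lies in no translate of a
proper abelian subvariety of $H_1^6$.
\end{rem}

\section{Notation Table}\label{sec:Notation}

\begin{longtable}{p{3.2cm}|p{11.5cm}}
Notation & Description\\\hline
$A$, $B$ & An admissible pair; $A=tq$ and $B=p$ in Sections
  \ref{sec:Calculating} and \ref{sec:Specializing}\\
$a$, $b$, $\ell$ & $t+9$, $3t+35$, $t+7$\\
$\beta$, $\beta'$ & Roots of $B$\\
$C$ & Unramified triple cover of $F$, Definition \ref{def:C}\\
$C_c$ & The cover $cs^3=\kappa$ of $C$\\
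$D_j$ & Divisor of poles of $t_j$ on $F$\\
$\Delta$ & Discriminant of $A-\nu B$\\
$E_k$ & The curve $x^3+y^3=k$\\
$F$ & Curve of ordered roots of $A-\nu B$\\
$\gamma$ & Deck transformation of $C\to F$\\
$H_k$ & The curve $uv(u+v)=k$\\
$\iota_j$ & Embeddings $H_{AB}(K(t))\to H_\kappa(K(C))$\\
$J$ & The curve $y^2=x(x^2+2013x+395136)$\\
$k(t)$ & $tpq$\\
$\kappa$ & $A(t_0)B(t_0)$\\
$\nu$, $n$ & Parameter of the pencil, and $(\nu+55)/3$\\
$p$, $q$ & $t^2+22t+125$, $t^2-22t-343$\\
$P$, $Q$ & Points of $H_{k(t)}$, Proposition \ref{prop:RankTwo}\\
$r_j$ & Cube roots of $B(t_j)/B(t_0)$\\
$\rho$ & Cube root of the resultant $A(\beta)A(\beta')$\\
$t_0,t_1,t_2$ & Roots of $A-\nu B$\\
$W$ & The homomorphism $(u,v)\mapsto uv'-vu'$\\
$[\zeta]$ & The automorphism $(u,v)\mapsto(\zeta u,\zeta v)$\\
\end{longtable}

\end{document}
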